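# Kontsevich's theorem at finite rank: homology beyond the stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich's theorem identifies the homology of the symplectic Lie algebra $\mathfrak g_n$ of a cyclic operad with graph homology in the limit $n\to\infty$. We state it at finite rank and determine the growth of the homology for each fixed $n\ge1$ in all three classical cases. In the Lie case we find its exact asymptotic density in every degree and every isotypic component. It follows that no stable range can be independent of the weight. In the commutative case we prove that the Gelfand–Fuks cohomology of formal Hamiltonian vector fields is infinite-dimensional in every dimension, and we find its order of growth.

## 1. Introduction

Work over $\mathbb Q$. Let $V$ be a symplectic space of dimension $N=2n$. Put $\mathrm{Sp}=\mathrm{Sp}(V)$ and $d=\dim\mathrm{Sp}=n(2n+1)$. Let $P$ be a cyclic operad with $P(0)=0$ and $P(1)=\mathbb Q$, and let $Q[j]=P(j-1)$ be its mated species. The Lie algebra called $QA_n$ in [Ma] is
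$$\mathfrak g_n=\bigoplus_{j\ge2}(Q[j]\otimes V^{\otimes j})_{\Sigma_j}=\mathfrak{sp}_{2n}\ltimes\mathfrak g_n^+ .$$
Its $j$-th summand has *weight* $j-2$. For the commutative, associative and Lie operads we write $\mathfrak c_n,\mathfrak a_n,\mathfrak l_n$, and we put $L=\mathfrak l_n^+$. Adjoining the linear Hamiltonians, of weight $-1$, to $\mathfrak c_n$ gives the Lie algebra $\mathfrak{ham}_{2n}$ of polynomial Hamiltonian vector fields.

Let $\mathcal G$ be the complex of oriented $Q$-graphs, not necessarily connected, with all valences at least 3. A graph with $k$ vertices and $e$ edges has degree $k$ and weight $2(e-k)$.

### Previous results

The main theorem of [Ma] is the primitive part of
$$H_*(\mathfrak g_\infty)\cong H_*(\mathfrak{sp}_\infty)\otimes H_*(\mathcal G).\tag{1}$$
Kontsevich [K] proved this for the three classical operads, Mahajan for set operads, and Conant–Vogtmann [CV] for all cyclic operads. Conant–Kassabov–Vogtmann [CKV] extended it to nontrivial representations of $\mathrm{Sp}$. Powell [Po] removed the unit and constructed a spectral sequence converging to the finite-rank homology. In degree $k$ and weight $w$, the proof of (1) applies when $n>k+w/2$. The proof of the finite-rank Theorem 2 of [Ma] also assumes that $n$ is large.

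For fixed $n$, the best results I know are the following.

* **Lie case.** Morita–Sakasai–Suzuki [MSS] showed by computer that $H_1(\mathfrak l_n)_{12}\neq0$ for $n\ge2$. For $n=1$ there are classes in weights 6 and 10; see [MS]. Morita's traces and the classes of [CKV] give infinite families in $H_1(L)$, in nontrivial representations.
* **Commutative case.** There is a stable range independent of the weight [GSh]. Gelfand–Kalinin–Fuks [GKF] found the first exotic class for $\mathfrak{ham}_2$. Computations by Perchik [Pe] and others [MKN, MF] give finitely many more. To my knowledge it has remained open, for every $n$, whether the total cohomology of $\mathfrak{ham}_{2n}$ is infinite-dimensional.

### Results

Write $[X:U]$ for the multiplicity of an irreducible $\mathrm{Sp}$-module $U$ in $X$. Limits involving $U$ are taken over those $w$ for which $-1\in\mathrm{Sp}$ acts on $U$ as $(-1)^w$. Put
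$$\delta_n=(1-N^{-2})^{-1}\prod_{a\ge1}(1-N^{-a})^{\dim L_a}.$$
This is positive, because $\dim L_a\sim N^{a+2}/a^2$. The letters $c,C$ denote positive constants, which may depend on $n$.

**Main Theorem.** *Let $n\ge1$.*

**(G)** *For every $P$ there are subcomplexes $\mathcal G^{\le1}\subset\mathcal G^{\le2}\subset\cdots\subset\mathcal G$ such that $\mathcal G^{\le n}$ contains all graphs with at most $n$ edges, and*
$$H_*(\mathfrak g_n)\cong H_*(\mathfrak{sp}_{2n})\otimes H_*(\mathcal G^{\le n}),\qquad H_*(\mathcal G^{\le n})\cong H_*(\mathfrak g_n^+)^{\mathrm{Sp}}.$$

**(L)** *For every irreducible $U$,*
$$\lim_{w\to\infty}\frac{[H_k(L)_w:U]}{[L_w:U]}=\begin{cases}\delta_n&k=1,\\ \delta_n/N^2&k=2,\\0&k\ge3.\end{cases}$$
*Moreover $[L_w:U]\sim\kappa_n(\dim U)N^ww^{-2-d/2}$ with $\kappa_n>0$. In particular, for even $w$,*
$$\dim H_1(\mathfrak l_n)_w\sim\delta_n\kappa_nN^ww^{-2-d/2}.$$

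**(C)** *For $\mathfrak g=\mathfrak c_n$ or $\mathfrak g=\mathfrak{ham}_{2n}$, and all large $w$,*
$$\exp\big(c\,w^{N/(N+1)}\big)\le\sum_{v\le w}\dim H_*(\mathfrak g)_v\le\exp\big(C\,w^{N/(N+1)}\big).$$

**(A)** *For all large even $w$,*
$$c\,N^ww^{-2-N^2-d/2}\le\dim H_*(\mathfrak a_n)_w\le C\,N^ww^{N^2}.$$

Part (G) gives (1) in the limit. It is a routine refinement of the known proof, and I claim no novelty for it. **The new results are (L), (C) and (A)**, which concern weights far outside the range $n>k+w/2$. They have the following consequences.

**Corollary.** *Let $n\ge1$.*

1. *The Gelfand–Fuks cohomology of formal Hamiltonian vector fields on $\mathbb R^{2n}$ is infinite-dimensional.*
2. *The map $H_1(\mathfrak l_n)\to H_1(\mathfrak l_{n+1})$ has infinite-dimensional cokernel. So in the Lie case, (1) has no stable range depending only on the degree.*
3. *The homology cobordism group of homology cylinders over a genus $n$ surface with one boundary component has abelianization of infinite rational rank.*

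For the group in 3, Massuyeau–Sakasai [MS] proved that the rank is positive. I do not claim that the new classes survive to $n=\infty$. Parts (C) and (A) do not determine the degrees in which the classes lie.

## 2. The graph model and the Euler series

**Proof of (G).** The Hochschild–Serre theorem gives
$$H_*(\mathfrak g_n)\cong H_*(\mathfrak{sp}_{2n})\otimes H_*(\mathfrak g_n^+)^{\mathrm{Sp}}.$$
The last factor is the homology of $(\Lambda\mathfrak g_n^+)_{\mathrm{Sp}}$.

A chain is a combination of wedges of $Q$-vertices whose legs are labelled by vectors. Define $\psi_n:\Lambda\mathfrak g_n^+\to\mathcal G$ by summing over all perfect matchings of the legs, weighting each edge by the symplectic product of its two labels. This is a chain map [CV, §2.5]. Indeed, mating two legs and matching the rest amounts to choosing a matching and contracting a non-loop edge. Let $\mathcal G^{\le n}$ be its image.

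By the first fundamental theorem of invariant theory, the corresponding map from $(V^{\otimes2e})_{\mathrm{Sp}}$ to the span of oriented chord diagrams is injective. Tensoring over $\mathbb Q\Sigma_{2e}$ is exact, so $\psi_n$ identifies $(\Lambda\mathfrak g_n^+)_{\mathrm{Sp}}$ with $\mathcal G^{\le n}$. A graph with at most $n$ edges is the image of the chain obtained by cutting its $i$-th edge and labelling the two ends by the symplectic basis vectors $p_i,q_i$. ∎

Let $K$ be the compact form of $\mathrm{Sp}$, with Haar probability measure $dg$, and let $u(g)=\operatorname{tr}(g|V)\in[-N,N]$. Put $T(t,g)=\sum_{w\ge1}t^w\operatorname{tr}(g|(\mathfrak g_n^+)_w)$. As in [Pe], the Euler characteristics $\chi_w$ of $H_*(\mathcal G^{\le n})_w$ satisfy
$$\chi(t):=\sum_w\chi_wt^w=\int_KF(t,g)\,dg,\qquad F(t,g)=\exp\Big(-\sum_{m\ge1}\frac{T(t^m,g^m)}m\Big).\tag{2}$$

## 3. The Lie case

The idea is that the adjoint module, after passing to an associated graded, is almost free over large finite-dimensional quotients of $L$. It was suggested by Anick's work on Hilbert series at their radius of convergence [An] and by the freeness theorem of Feigin–Fuchs [FF]. Neither result is used in the proof.

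In this section graded spaces have finite-dimensional pieces, in degrees $\ge0$. We write $X(t)$ for the Hilbert series of $X$. Call $X$ **small** if $X(t)$ converges for some $t>1/N$.

### 3.1. Densities

Let $X=(X_w)$ be a sequence of virtual characters of $K$ with $X_w(-g)=(-1)^wX_w(g)$. All graded representations below have this parity. Call $X$ **tame** if

* $|X_w(g)|\le C(w+1)^{-2}\max(|u(g)|,\rho)^w$ for some $C$ and some $\rho<N$, and
* $w^2X_w(g)/u(g)^{w+2}$ has a limit $\delta(X)$ as $(w,g)\to(\infty,1)$.

We call $\delta(X)$ the *density* and $\mu(X)=\sum_wX_w(1)N^{-w}$ the *mass*.

**Lemma 1.**

(a) *Small representations are tame of density 0, and $L$ is tame of density 1.*

(b) *If $X,Y$ are tame, so is $X\otimes Y$, and $\delta(X\otimes Y)=\delta(X)\mu(Y)+\mu(X)\delta(Y)$.*

(c) *There is $\kappa_n>0$ such that, for tame $X$,*
$$[X_w:U]=(\delta(X)\dim U+o(1))\,\kappa_nN^ww^{-2-d/2}.$$

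*Proof.* (a) The first claim is clear. Let $\mathfrak f$ be the free Lie algebra on $V$. Witt's character formula gives $\operatorname{ch}\mathfrak f_j=u^j/j+O(N^{j/2})$, uniformly on $K$. Since $L_w$ is the kernel of the surjective bracket $V\otimes\mathfrak f_{w+1}\to\mathfrak f_{w+2}$,
$$\operatorname{ch}L_w=\frac{u^{w+2}}{(w+1)(w+2)}+O(N^{w/2}).$$

(b) The first condition follows from $\sum_a(a+1)^{-2}(w-a+1)^{-2}=O((w+1)^{-2})$. For the second, consider the terms
$$\frac{X_a(g)}{u^a}\cdot\frac{w^2Y_{w-a}(g)}{u^{w-a+2}},\qquad a\le w/2 .$$
Near $g=1$ they are dominated by $C(a+1)^{-2}$, and they converge to $X_a(1)N^{-a}\delta(Y)$. The terms with $a>w/2$ are symmetric.

(c) We have $[X_w:U]=\int X_w\operatorname{ch}U\,dg$. Outside any neighbourhood of $\pm1$, the integrand is $O(\rho_1^w)$ with $\rho_1<N$. Near $\pm1$, its ratio to $w^{-2}|u|^{w+2}$ approaches $\delta(X)\dim U$. Finally, $|u|$ attains its maximum exactly at $\pm1$, nondegenerately. So Laplace's method gives $\int|u|^{w+2}dg\sim\kappa_nN^ww^{-d/2}$. ∎

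### 3.2. Tensor algebras are almost free

Let $\mathfrak q$ be a finite-dimensional, positively graded Lie algebra. Call a graded $\mathfrak q$-module $M$ **almost free** if $H_i(\mathfrak q;M)$ is small for every $i>0$. Small modules are almost free. By the long exact sequence, the property passes to direct summands, to quotients by small submodules, and to submodules with small quotient.

**Lemma 2.** *Let $W=E\oplus W'$ be a positively graded $\mathfrak q$-module, with $E$ finite-dimensional and faithful and $W'$ trivial. Suppose that $W(t)$ converges for $t<1$ and that $W(1/N)=1$. Then $\bigoplus_jW^{\otimes j}$ is almost free.*

*Proof.* We combine a Bochner–Kodaira identity with a large deviation bound.

Complexify, and choose a Hermitian product on $W$ for which $E\perp W'$ and distinct degrees are orthogonal. Let $\mathcal B$ be the finite-dimensional $*$-algebra $\operatorname{End}E\oplus\mathbb C\,\mathrm{id}_{W'}$. Since $W(1/N)=1$, the formula $\sigma(b)=\operatorname{Tr}(N^{-\deg}b)$ defines a state on $\mathcal B$.

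For homogeneous $\xi,\xi'\in\mathfrak q$, the number $\sigma([\xi'^*,\xi])$ vanishes if the degrees differ. If both have degree $a$, it equals $(1-N^{-a})\sigma(\xi'^*\xi)$. By faithfulness this Hermitian form on $\mathfrak q$ is positive definite. Choose a homogeneous orthonormal basis $(\xi_a)$ for it. On $\Lambda\mathfrak q$, let $\epsilon_a$ be exterior multiplication by $\xi_a$, with adjoint $\iota_a$.

For $b\in\mathcal B$, let $b^{(j)}$ be the sum of the $j$ operators on $W^{\otimes j}$ that apply $b$ in one factor. The differential of $\Lambda\mathfrak q\otimes W^{\otimes j}$ is $\partial_0\otimes1\pm D$, where $\partial_0$ is the differential of $\Lambda\mathfrak q$ and $D=\sum_a\iota_a\otimes\xi_a^{(j)}$. From $\iota_a\epsilon_b+\epsilon_b\iota_a=\delta_{ab}$ we get
$$DD^*+D^*D=\sum_a1\otimes\xi_a^{(j)}(\xi_a^{(j)})^*+\sum_{a,b}\epsilon_b\iota_a\otimes[\xi_b^*,\xi_a]^{(j)}.$$
The first sum is nonnegative. Let $(h_\alpha)$ be a Hermitian basis of $\ker\sigma$. On $\Lambda^i\mathfrak q\otimes W^{\otimes j}$ the second sum equals
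$$ij+\sum_\alpha B_\alpha\otimes h_\alpha^{(j)},$$
with operators $B_\alpha$ independent of $j$.

Let $i\ge1$, and let $x\in\Lambda^i\mathfrak q\otimes W^{\otimes j}$ be a harmonic unit vector. Then $\|Dx\|$ and $\|D^*x\|$ are at most $\|\partial_0\|$. Hence
$$j\le2\|\partial_0\|^2+\sum_\alpha\|B_\alpha\|\,\|h_\alpha^{(j)}x\|.$$
Choose $\varepsilon>0$ with $\varepsilon\sum\|B_\alpha\|\le1/4$. Let $\Pi_\alpha$ be the spectral projection of $h_\alpha^{(j)}$ for eigenvalues of modulus greater than $\varepsilon j$. Then $\|h_\alpha^{(j)}x\|\le\varepsilon j+j\|h_\alpha\|\|\Pi_\alpha x\|$. So for all large $j$,
$$\sum_\alpha\|\Pi_\alpha x\|^2\ge c>0,\tag{3}$$
with $c$ independent of $j$ and $x$.

The trace of $N^{-\deg}\Pi_\alpha$ on $W^{\otimes j}$ equals $\Pr(|Z_1+\dots+Z_j|>\varepsilon j)$. Here the $Z_l$ are independent, each with the spectral distribution of $h_\alpha$ in the state $\sigma$. They are bounded and have mean zero. By Hoeffding's inequality the trace is at most $2e^{-c'j}$, with $c'>0$.

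The complex is finite-dimensional in each total internal degree, so harmonic vectors represent its homology. Multiply (3) by $N^{-\deg x}$ and sum over a homogeneous orthonormal basis of harmonic vectors. Writing $P_j(t)$ for the Hilbert series of $H_i(\mathfrak q;W^{\otimes j})$, we obtain $P_j(1/N)\le Ce^{-c'j}$.

Fix $t_1\in(1/N,1)$. Trivially $P_j(t_1)\le CW(t_1)^j$. Hölder's inequality gives
$$P_j(N^{s-1}t_1^s)\le Ce^{-c'(1-s)j}W(t_1)^{sj}.$$
For small $s>0$ this is summable over $j$. ∎

### 3.3. A filtration of the adjoint module

For a Lie algebra $\mathfrak m$, let $\lambda(\mathfrak m)$ be the quotient of $S^2\mathfrak m$ by the relations $([a,b],c)=(a,[b,c])$. Derivations of $\mathfrak m$ act on it, and inner derivations act trivially. We use three standard facts.

* A graded subalgebra of $\mathfrak f$ is free on any graded complement of its commutator subalgebra. Commuting elements of $\mathfrak f$ are proportional. Both follow from the Shirshov–Witt theorem.
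* If $\mathfrak m$ is free on $W$, there is an exact sequence [K]
$$0\to\lambda(\mathfrak m)\to W\otimes\mathfrak m\to\mathfrak m\to W\to0.\tag{4}$$
Thus $\lambda(\mathfrak m)=\bigoplus_{j\ge2}\lambda_j(W)$, where $\lambda_j(W)$ is a natural direct summand of $W^{\otimes j}$.
* The Lie algebra $\mathfrak l_n=\lambda(\mathfrak f)$ is isomorphic to the Lie algebra of derivations of $\mathfrak f$ that kill $\omega=\sum[p_i,q_i]$. Its adjoint action is the natural action on $\lambda(\mathfrak f)$ [K].

The element $\operatorname{ad}\omega\in L_2$ is central in $L$ and spans $L\cap\operatorname{ad}\mathfrak f$. Put $\bar L=L/\mathbb Q\operatorname{ad}\omega$. All filtrations below are graded, $\mathrm{Sp}$-stable and finite in each degree.

**Proposition 3.** *For each $A\ge2$ there is a graded $\mathrm{Sp}$-stable ideal $J\subset\bar L_{\ge A}$, with $\mathfrak r=\bar L/J$ finite-dimensional, having the following property. For every $B\ge3$, the $\bar L$-module $L_{\ge B}$ has a filtration whose associated graded $M_B$ is killed by $J$ and is almost free over $\mathfrak r$.*

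*Proof.* Let $I=\mathfrak f_{>A}$, $\mathfrak n=\mathfrak f/I$ and $W=I/[I,I]$, all graded by length. Put $p(t)=\prod_{a\le A}(1-t^a)^{\dim\mathfrak f_a}$. Since $I$ is free, the Poincaré–Birkhoff–Witt theorem gives
$$(1-W(t))\,p(t)=1-Nt.\tag{5}$$
So $W(t)$ converges for $t<1$, and $W(1/N)=1$.

*The ideal $J$.* The Lie algebra of derivations $\mathfrak d=L+\operatorname{ad}\mathfrak f$ satisfies $\mathfrak d/\operatorname{ad}\mathfrak f=\bar L$. It acts on
$$E=W/W_{>2A+1}=\mathfrak f_{>A}/\mathfrak f_{>2A+1}.$$
Let $\mathfrak q$ be its image in $\operatorname{End}E$. The image of $\operatorname{ad}\mathfrak f$ is $\mathfrak n$: the ideal $I$ acts trivially, while a nonzero element of degree at most $A$ acts nontrivially on $\mathfrak f_{A+1}$. Put $\mathfrak r=\mathfrak q/\mathfrak n=\bar L/J$.

A derivation $\xi$ of weight less than $A$ that acts trivially on $E$ kills $\mathfrak f_{A+1}$ and $\mathfrak f_{A+2}$. Then $[\xi V,\mathfrak f_{A+1}]=0$, so $\xi=0$. Hence $J\subset\bar L_{\ge A}$.

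*An almost free module.* Filter $\lambda(I)$ using the lower central series of $I$. The quotients are the $\mathfrak d$-modules $\lambda_j(W)$. Refine this by the tensor product filtration induced by
$$W\supset W_{>2A+1}\supset W_{>2A+2}\supset\cdots.$$
The associated graded of $W$ is $W^\circ=E\oplus W'$ with $W'$ trivial. That of $\lambda(I)$ is therefore the $\mathfrak q$-module $X=\bigoplus_j\lambda_j(W^\circ)$.

By Lemma 2, $X$ is almost free over both $\mathfrak q$ and $\mathfrak n$. In the spectral sequence
$$H_a(\mathfrak r;H_b(\mathfrak n;X))\Rightarrow H_{a+b}(\mathfrak q;X),$$
the finitely many nonzero terms with $b>0$ are small. So $X_{\mathfrak n}=H_0(\mathfrak n;X)$ is almost free over $\mathfrak r$.

*Comparison with $\lambda(\mathfrak f)$.* Let $Y$ be the image of $\lambda(I)\to\lambda(\mathfrak f)$, with the image filtration. The space $\lambda(\mathfrak f)$ is spanned by the elements $(v,y)$ with $v\in V$. If $a,b\in I$, then $(v,[a,b])=([v,a],b)\in Y$. Thus $\lambda(\mathfrak f)/Y$ is a quotient of $V\otimes\mathfrak f/[I,I]$, and is small.

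Inner derivations kill $Y$, so we have a surjection $X_{\mathfrak n}\to\operatorname{gr}Y$. We show that its kernel is small. Write $\equiv$ for equality modulo series with radius of convergence greater than $1/N$. The Euler characteristic of $\Lambda\mathfrak n\otimes X$, together with (4) and (5), gives
$$X_{\mathfrak n}(t)\equiv p(t)X(t)=(Nt-1)I(t)+p(t)W(t)\equiv(Nt-1)\mathfrak f(t)\equiv\lambda(\mathfrak f)(t)\equiv Y(t).$$
So the kernel is small, and $\operatorname{gr}Y$ is an almost free $\mathfrak r$-module.

Extend the filtration to $\lambda(\mathfrak f)$ by filtering $\lambda(\mathfrak f)/Y$ by degree. This adds a small trivial summand to the associated graded. Finally, restrict to weights $\ge B$, which changes it by a finite-dimensional module. ∎

### 3.4. Proof of (L)

Fix $U$. For a graded representation $H$, let $\bar\delta(H)$ and $\underline\delta(H)$ be the upper and lower limits of $[H_w:U]/[L_w:U]$. For tame $H$, both equal $\delta(H)$. Inequalities between representations refer to multiplicities in each weight.

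The space $L_{\ge B}$ has density 1, and its mass $\varepsilon_B$ tends to 0 as $B\to\infty$. Fix $A$, and take $J$, $\mathfrak r$ and $M_B$ from Proposition 3. Implied constants may depend on $A$ and $k$, but not on $B$.

**Step 1.** Exterior multiplication $L_{\ge B}\otimes\Lambda^k\bar L\to\Lambda^{k+1}\bar L$ is a chain map up to sign. Its cokernel is finite-dimensional. It preserves the number of factors of weight $\ge B$, and it is injective where that number is 1. So its kernel vanishes for $k=0$. For $k\ge1$ the kernel is at most $L_{\ge B}^{\otimes2}\otimes L^{\otimes(k-1)}$, which has density $O(\varepsilon_B)$ by Lemma 1.

Therefore the upper densities of $H_{k+1}(\bar L)$ and $H_k(\bar L;L_{\ge B})$ differ by $O(\varepsilon_B)$, and so do the lower densities.

**Step 2.** The filtration and the Hochschild–Serre spectral sequence for $J$ give
$$H_k(\bar L;L_{\ge B})\le H_k(\bar L;M_B)\le\bigoplus_{i+j=k}H_i(\mathfrak r;M_B)\otimes L_{\ge A}^{\otimes j}.$$
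For the second inequality, filter $H_j(J)$ by weight, so that $\mathfrak r$ acts trivially on the quotients, and use $H_j(J)\le L_{\ge A}^{\otimes j}$.

For $i>0$, the space $H_i(\mathfrak r;M_B)$ is small, with mass at most $\mu(\Lambda\mathfrak r)\varepsilon_B$. For $i=0$, it is at most $L_{\ge B}$. Lemma 1 now gives
$$\bar\delta\big(H_k(\bar L;M_B)\big)\le\varepsilon_A^k+O(\varepsilon_B).\tag{6}$$
Let $B\to\infty$ and then $A\to\infty$. By Step 1, $H_{k+1}(\bar L)$ has density 0 for every $k\ge1$.

**Step 3.** The module $M_B$ is almost free. So the character of $H_0(\bar L;M_B)=H_0(\mathfrak r;M_B)$ differs by small characters from that of $L_{\ge B}\otimes\sum_i(-1)^i\Lambda^i\mathfrak r$. It is therefore tame, of density
$$\pi_A=\prod_a(1-N^{-a})^{\dim\mathfrak r_a}.$$
Since $J\subset\bar L_{\ge A}$, we have $\pi_A\to\delta_n$. The spectral sequence of the filtration gives
$$H_0(\bar L;M_B)-H_1(\bar L;M_B)\le H_0(\bar L;L_{\ge B})\le H_0(\bar L;M_B).$$
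Use (6) and Step 1, and let $B\to\infty$. This yields
$$\pi_A-\varepsilon_A\le\underline\delta(H_1(\bar L))\le\bar\delta(H_1(\bar L))\le\pi_A.$$
So $H_1(\bar L)$ has density $\delta_n$.

**Step 4.** The central extension $L\to\bar L$ has the Gysin sequence
$$H_{k+1}(\bar L)_w\to H_{k-1}(\bar L)_{w-2}\to H_k(L)_w\to H_k(\bar L)_w\to H_{k-2}(\bar L)_{w-2}.$$
By Lemma 1(c), $[L_{w-2}:U]/[L_w:U]\to N^{-2}$. The three limits in (L) follow. The remaining assertions follow from Lemma 1(c) and (G). ∎

## 4. The commutative case

Here
$$T(t,g)=t^{-2}\Big(\frac1{\det(1-tg)}-1-t\,u(g)-t^2\operatorname{tr}(g|S^2V)\Big),$$
and (2) converges for $|t|<1$. It is the Euler series of the relative homology $H_*(\mathfrak c_n,\mathfrak{sp}_{2n})$. For $H_*(\mathfrak{ham}_{2n},\mathfrak{sp}_{2n})$ the Euler series is
$$\tilde\chi(t)=\int_K\det(1-t^{-1}g)F(t,g)\,dg.$$
We approach $t=1$ along a complex ray. Put $\phi=\pi/(N+1)$, $\eta=e^{i\phi}$ and $Z=\zeta(N+1)$.

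**Proposition 4.** *As $s\downarrow0$, both $\log|\chi(e^{-\eta s})|$ and $\log|\tilde\chi(e^{-\eta s})|$ are asymptotic to $Z\cos\phi\cdot s^{-N}$.*

*Proof.* **The limiting phase.** Let
$$h(x)=-\prod_{j=1}^n(\eta^2+x_j^2)^{-1}.$$
Since $\eta^{N+1}=-1$, we have $h(x)=\eta-\eta^{-1}\sum x_j^2+O(|x|^4)$. On $\mathbb R^n$ the function $h$ tends to 0 at infinity. We claim that
$$\operatorname{Re}h(x)<\cos\phi\qquad\text{for real }x\ne0.\tag{7}$$
Put $\psi_j=\arg(\eta^2+x_j^2)\in(0,2\phi]$. Then
$$\operatorname{Re}h=-\cos\Big(\sum_j\psi_j\Big)\prod_j\frac{\sin\psi_j}{\sin2\phi}.$$
If $n\ge2$, then $2\phi<\pi/2$, so the product lies in $(0,1]$. Also $\sum\psi_j\le\pi-\phi$, with equality only at $x=0$. This gives (7). If $n=1$, the expression is $-\sin(2\psi_1)/\sqrt3$. Its unique maximum on $(0,2\pi/3]$ is $1/2$, at the right endpoint. This gives (7) again.

**Uniform estimates.** Let $g_\theta$ have eigenvalues $e^{\pm i\theta_j}$. Let $\mathbb D$ be the complex polydisc $|x_j|\le\frac16\cos\phi$. The function $(1-e^{-z})^{-1}-z^{-1}$ is bounded for $|\operatorname{Re}z|\le1$ and $|\operatorname{Im}z|\le3\pi/2$. Apply this with $z=s(\eta\pm ix_j)$. As $s\to0$, we get
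$$-s^NT(e^{-\eta s},g_{sx})=h(x)+O(s),\tag{8}$$
uniformly for $x\in\mathbb D$ and for real $x\in[-\pi/s,\pi/s]^n$.

For $x\in\mathbb D\cup\mathbb R^n$ and every $s>0$, we also have
$$|T(e^{-\eta s},g_{sx})|\le\sum_{w\ge1}\dim S^{w+2}V\cdot e^{-ws\cos\phi/2}\le Cs^{-N}.\tag{9}$$

Write $F(e^{-\eta s},g_{sx})=\exp(s^{-N}G_s(x))$, where
$$G_s(x)=-\sum_{m\ge1}m^{-N-1}\,(ms)^NT(e^{-\eta ms},g_{msx}).$$
By (8), (9) and dominated convergence, $G_s\to Zh$ uniformly on $\mathbb D$. Each $G_s$ is holomorphic, symmetric, and even in each variable. Cauchy's estimates therefore give, for real $x$ near 0,
$$G_s(x)=G_s(0)-a_s|x|^2+O(|x|^4),\qquad G_s(0)\to Z\eta,\qquad a_s\to a:=Z\eta^{-1}.\tag{10}$$
The error is uniform in $s$, and $\operatorname{Re}a>0$. Fix $r>0$ such that $\operatorname{Re}(G_s(x)-G_s(0))\le-c|x|^2$ for $|x|\le r$ and small $s$.

Now let $x\in[-\pi/s,\pi/s]^n$. For each $m\ge2$, reduce $msx$ modulo $2\pi$ and apply (7) and (8). The bound (9) controls the tail of the sum. This gives, uniformly in $x$,
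$$\operatorname{Re}G_s(x)\le\operatorname{Re}h(x)+(Z-1)\cos\phi+o(1).$$
By (7), $\operatorname{Re}(G_s(x)-G_s(0))\le-c$ for $|x|\ge r$ and small $s$.

**The integral.** Weyl's integration formula writes $\chi$ as an integral over $\theta\in[-\pi,\pi]^n$, with density proportional to
$$\prod_{i<j}(\cos\theta_i-\cos\theta_j)^2\prod_j\sin^2\theta_j.$$
The lowest Taylor term $\Delta$ of this density is a nonzero, nonnegative homogeneous polynomial of degree $2n^2$. The region $|\theta|>rs$ contributes at most $|F(e^{-\eta s},1)|e^{-cs^{-N}}$. On the rest, substitute $\theta=s^{n+1}y$. By (10) and dominated convergence,
$$\chi(e^{-\eta s})=F(e^{-\eta s},1)\,s^{(n+1)d}\Big(\int_{\mathbb R^n}\Delta(y)e^{-a|y|^2}dy+o(1)\Big).$$
By homogeneity the integral equals $a^{-d/2}\int\Delta(y)e^{-|y|^2}dy$, which is nonzero. This proves the claim for $\chi$.

The extra factor in $\tilde\chi$ is bounded. On $|x|\le r$ it equals $s^N\big(\prod_j(\eta^2+x_j^2)+o(1)\big)$. So it multiplies the asymptotic formula by $(\eta s)^N$. ∎

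**Proof of (C).** Let $b_v=\dim H_*(\mathfrak g,\mathfrak{sp}_{2n})_v$. This vanishes for $v<-N$. Counting chains gives
$$\sum_vb_ve^{-yv}\le C\exp T(e^{-y},1)\le\exp(C_1y^{-N})\qquad(0<y\le1).$$
Take $y=C_2w^{-1/(N+1)}$. Then
$$\sum_{v\le w}b_v\le\exp(yw+C_1y^{-N})\le\exp(Cw^{N/(N+1)}).$$
If $C_2$ is large enough, we also have
$$\sum_{v>w}b_ve^{-yv}\le\exp\big(-yw/2+C_1(y/2)^{-N}\big)\le1.$$
Apply Proposition 4 with $s=y/\cos\phi$. Since $b_v$ bounds the modulus of the Euler characteristic in weight $v$,
$$1+e^N\sum_{v\le w}b_v\ge\exp(cy^{-N}).$$
This proves both bounds for relative homology. For $\mathfrak c_n$ the theorem follows from (G).

For $\mathfrak{ham}_{2n}$ the upper bound follows from the same count of chains. For the lower bound, put $\mathfrak k=\mathfrak{sp}_{2n}$. The cochain algebra $C^*(\mathfrak g)$ has a $\mathfrak k$-connection of weight 0, given by the projection $\mathfrak g\to\mathfrak k$. By H. Cartan's theorem its basic cohomology equals its equivariant cohomology. This gives a weight-preserving spectral sequence [GSt, Chapters 5–6]
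$$(S\mathfrak k^*)^{\mathfrak k}\otimes H^*(\mathfrak g)\Rightarrow H^*(\mathfrak g,\mathfrak k),$$
with $\mathfrak k^*$ in degree 2. Relative cochains of weight $v$ have degree at most $v+2N$. Hence $b_v\le(v+2N+1)^d\dim H_*(\mathfrak g)_v$. This polynomial factor does not affect the bound. ∎

## 5. The associative case

The weight $w$ part of $\mathfrak a_n$ consists of cyclic words of length $w+2$. Its character is $u^{w+2}/(w+2)+O(N^{w/2})$. Therefore
$$F(t,g)=\exp\Big(t^{-2}\big[\log(1-tu)+tu+t^2u^2/2\big]\Big)R(t,g).$$
Here $R$ is continuous, holomorphic in $|t|<N^{-1/2}$, and positive for real $t$.

Fix $r$ with $1/N<r<(N^2-1)^{-1/2}$. The even function $\chi$ continues holomorphically to the disc $|t|\le r$ slit along $[-r,-1/N]$ and $[1/N,r]$. The integrand is uniformly bounded there, because $\operatorname{Re}t^{-2}>0$ near the slits. For $1/N<t\le r$, dominated convergence gives
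$$\operatorname{Im}\chi(t+i0)=-\sin(\pi t^{-2})\int_{u>1/t}(tu-1)^{t^{-2}}e^{u/t+u^2/2}R(t,g)\,dg.$$
This is positive, since $N^2-1<t^{-2}<N^2$ and $N^2$ is even.

Put $y=N-1/t$. The set $\{u>N-y/2\}$ has measure at least $cy^{d/2}$, and $-\sin(\pi t^{-2})\ge cy$. Thus $\operatorname{Im}\chi(t+i0)\ge cy^{1+N^2+d/2}$. For even $w$, Cauchy's formula gives
$$\chi_w=\frac2\pi\int_{1/N}^r\operatorname{Im}\chi(t+i0)\,t^{-w-1}dt+O(r^{-w}).$$
Restricting the integral to $1/w\le Nt-1\le2/w$ shows that $\chi_w\ge cN^ww^{-2-N^2-d/2}$ for large even $w$. With (G), this is the lower bound in (A).

For $0<t<1/N$, the Hilbert series of $\Lambda\mathfrak a_n^+$ is at most $\exp T(t,1)$. At $t=(1-1/w)/N$ this is $O(w^{N^2})$, which gives the upper bound. ∎

## 6. Proof of the Corollary

1. The Gelfand–Fuks cohomology is $\bigoplus_wH_*(\mathfrak{ham}_{2n})_w^*\otimes\mathbb R$. Apply (C).

2. The map preserves weight. By (L), along even weights its source has exponential growth rate $2n$ and its target has rate $2n+2$.

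3. Call the group $\mathcal H$. We use two facts recalled in [MS]. First, a symplectic expansion gives a homomorphism $\varrho:\mathcal H\to\exp(\widehat L)\rtimes\mathrm{Sp}$. Second, on the $w$-th term of the Johnson filtration, $\log\varrho$ begins in weight $w$ with the Johnson homomorphism, whose image spans $L_w$ by a theorem of Garoufalidis–Levine and Habegger.

   By the Baker–Campbell–Hausdorff formula, $(\exp\xi,g)\mapsto[\xi]$ is a homomorphism to the abelian group $\prod_wH_1(\mathfrak l_n)_w$. The image of $\mathcal H$ contains an element with leading term in weight $w$ whenever $H_1(\mathfrak l_n)_w\ne0$. By (L), this holds for all large even $w$. These elements are linearly independent. ∎

## References

* [An] D. Anick, *The smallest singularity of a Hilbert series*, Math. Scand. 51 (1982).
* [CKV] J. Conant, M. Kassabov, K. Vogtmann, *Hairy graphs and the unstable homology of Mod(g,s), Out(Fₙ) and Aut(Fₙ)*, J. Topol. 6 (2013); *Higher hairy graph homology*, Geom. Dedicata 176 (2015).
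* [CV] J. Conant, K. Vogtmann, *On a theorem of Kontsevich*, Algebr. Geom. Topol. 3 (2003).
* [FF] B. Feigin, D. Fuchs, *Homology of the Lie algebra of vector fields on the line*, Funct. Anal. Appl. 14 (1980).
* [GKF] I. Gelfand, D. Kalinin, D. Fuks, *Cohomology of the Lie algebra of Hamiltonian formal vector fields*, Funct. Anal. Appl. 6 (1972).
* [GSh] V. Guillemin, S. Shnider, *Some stable results on the cohomology of the classical infinite-dimensional Lie algebras*, Trans. Amer. Math. Soc. 179 (1973).
* [GSt] V. Guillemin, S. Sternberg, *Supersymmetry and Equivariant de Rham Theory*, Springer, 1999.
* [K] M. Kontsevich, *Formal (non)commutative symplectic geometry*, The Gelfand Mathematical Seminars 1990–1992, Birkhäuser, 1993.
* [Ma] S. Mahajan, *Symplectic operad geometry and graph homology*, arXiv:math/0211464.
* [MF] S. Mohammadzadeh, D. Fuchs, *Cohomology of the Lie algebra $\mathfrak H_2$: experimental results and conjectures*, Funct. Anal. Appl. 48 (2014).
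* [MKN] K. Mikami, H. Kodama, Y. Nakae, *Higher weight Gel'fand–Kalinin–Fuks classes of formal Hamiltonian vector fields of symplectic $\mathbb R^2$*, arXiv:1210.1662.
* [MS] G. Massuyeau, T. Sakasai, *Morita's trace maps on the group of homology cobordisms*, arXiv:1606.08244.
* [MSS] S. Morita, T. Sakasai, M. Suzuki, *An abelian quotient of the symplectic derivation Lie algebra of the free Lie algebra*, arXiv:1608.07645.
* [Pe] J. Perchik, *Cohomology of Hamiltonian and related formal vector field Lie algebras*, Topology 15 (1976).
* [Po] G. Powell, *Cyclic operads, Koszul complexes, and hairy graph complexes*, arXiv:2512.20256.
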